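\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ha}{\mathcal H}

\title{A monotonicity formula for equatorial sections and the Fraser--Li and Yau conjectures under desingularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a monotonicity identity that transfers the flux of a free boundary minimal hypersurface of the unit ball to any equatorial disk. We use it to show that the Fraser--Li conjecture, in its strong form, passes from a non-flat hypersurface $\Sigma$ to every embedded free boundary minimal hypersurface that is close, as a varifold, to the union of $\Sigma$ with finitely many equatorial disks. The dimension, the positions of the disks and their multiplicities are arbitrary, and no symmetry is assumed.

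The last section contains the corresponding theorem for Yau's conjecture on the first eigenvalue of minimal hypersurfaces of the sphere.
\end{abstract}

\section{Introduction}
The purpose of this paper is to determine the first Steklov eigenvalue of free boundary minimal hypersurfaces that have no symmetry and whose topology is not known. The linear functions on such a hypersurface $M$ of the unit ball in $\R^{n+1}$ are Steklov eigenfunctions with eigenvalue $1$. Fraser and Li \cite{FL} conjectured that $\sigma_1(M)=1$ whenever $M$ is embedded. Counting with multiplicity, and including $\sigma_0=0$, we set
\[
N(M):=\#\{j\ge 0:\sigma_j(M)\le 1\}.
\]
If $M$ is not flat, then $N(M)\ge n+2$. Equality means that $\sigma_1(M)=1$ and that all first eigenfunctions are linear. We call this the \emph{strong form} of the conjecture (cf.\ \cite{KM}). The model for these questions is Yau's conjecture \cite{Yau} that $\lambda_1=n$ for closed embedded minimal hypersurfaces of $\Sp^{n+1}$.

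Choi and Wang \cite{CW} and Fraser and Li \cite{FL} obtained half of the conjectured bounds. The sharp value is known under reflection symmetries, by work of Choe and Soret \cite{CS}, McGrath \cite{McG}, and Kusner and McGrath \cite{KM}, and for isoparametric hypersurfaces, by work of Tang and Yan \cite{TY}. Recently Parise and Zhu \cite{PZ} settled the case of free boundary annuli, Chen \cite{Chen} that of constant scalar curvature, and Pigazzini \cite{Pig} that of Wiygul's stacked Clifford tori.

A principal way of producing embedded examples is to desingularize a union of known ones. For instance, the surfaces of Kapouleas and Li \cite{KL} and of Ketover \cite{Ket} converge to the union of the critical catenoid and a disk. Our main result controls every possible desingularization of a hypersurface with equatorial disks.

\begin{theorem}\label{main}
Let $n\ge2$ and let $\Sigma$ be a non-flat embedded free boundary minimal hypersurface of the unit ball in $\R^{n+1}$. Let $P_1,\dots,P_k$ be equatorial disks and $m_1,\dots,m_k$ positive integers. If embedded free boundary minimal hypersurfaces $M_i$ converge as varifolds to $\Sigma+m_1P_1+\dots+m_kP_k$, then
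\[
N(M_i)\le N(\Sigma)\qquad\text{for all large } i.
\]
In particular, if $\Sigma$ satisfies the strong Fraser--Li conjecture, then so does $M_i$ for all large $i$.
\end{theorem}

The pieces of the limit may be tangent, and any number of them may pass through one submanifold of codimension two. Nothing is assumed about the way in which $M_i$ resolves the crossings or joins the sheets over a multiple disk. Theorem \ref{sphere} is the same statement for Yau's conjecture. These results do not settle either conjecture in general. Nor do they determine $\sigma_1(M_i)$ when the limit has two curved pieces, although Theorem \ref{general} still applies in that case.

The proof has two parts. The first builds on the monotonicity formula of Volkmann \cite{Vol}, who tested the first variation with the gradient of the Neumann Green's function of the disk. We use the Green's function for the Robin condition $\partial_ru=u$ and weight it with the distance to an equatorial disk. This function involves a line of image charges, as does the vector field of Brendle \cite{Bre}. The outcome is a sharp Poincar\'e inequality on the disk (Theorem \ref{poincare}), which implies that attaching a disk never increases $N$. The second part shows that embeddedness forces limits of eigenfunctions to take the same values on crossing sheets (Proposition \ref{coupling}). It rests on a local form of Choi and Wang's use of Reilly's formula \cite{Rei}, which survives passage to varifold limits.

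Section \ref{setting} fixes the notation. The two parts of the proof occupy Sections \ref{monotonicity} and \ref{crossing}, and they are combined in Section \ref{applications}. Section \ref{closed} deals with the sphere.

\section{The setting}\label{setting}
Let $n\ge 2$, let $B$ be the open unit ball of $\R^{n+1}$, and put $\omega:=\Ha^{n-1}(\Sp^{n-1})$. By a \emph{free boundary minimal hypersurface} we mean a compact, connected, smoothly embedded minimal hypersurface $S\subset\overline B$ that meets $\partial B$ orthogonally along $\partial S=S\cap\partial B$. It is real analytic in $B$ and satisfies
\begin{equation}\label{first variation}
\int_S{\rm div}_SX=\int_{\partial S}X\cdot x
\end{equation}
for all $C^1$ vector fields $X$. Integrals are taken with respect to Hausdorff measure unless another measure is shown. A \emph{disk} is a set $P=\overline B\cap\{h=0\}$, where $h(x)=x\cdot e$ and $|e|=1$. The disks are the only flat free boundary minimal hypersurfaces.

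For $f,g\in H^1(S)$ let
\[
Q_S(f,g):=\int_S\nabla f\cdot\nabla g-\int_{\partial S}fg,\qquad Q_S(f):=Q_S(f,f).
\]
Then $Q_S(\ell,\cdot)=0$ for linear functions $\ell$, and $N(S)$ is the largest dimension of a subspace on which $Q_S\le0$. The distinct Steklov eigenvalues of a disk are $0,1,2,\dots$, and its eigenfunctions are the homogeneous harmonic polynomials. Therefore
\begin{equation}\label{disk}
\int_{\partial P}g=0\quad\Longrightarrow\quad Q_P(g)\ge0,\ \text{with equality only for linear $g$.}
\end{equation}

A \emph{configuration} is a varifold $V=\sum_j m_jS_j$, where the $S_j$ are finitely many distinct free boundary minimal hypersurfaces and the $m_j$ are positive integers. We write $\mu$ for its weight measure, and $Z$ for the set of points of $B$ that lie on at least two of the $S_j$. A point $z\in Z$ is \emph{regular} if, near $z$, the set $Z$ is a smooth $(n-1)$-dimensional submanifold along which all the $S_j$ containing $z$ meet pairwise transversally.

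The non-regular points of $Z$ form a relatively closed $\Ha^{n-1}$-null subset of $B$. Indeed, the set where $S_j$ and $S_l$ are tangent is analytic. It has dimension less than $n-1$, since otherwise uniqueness in the Cauchy problem would give $S_j=S_l$. Moreover, a third hypersurface either contains a given component of the transversal intersection or meets it in a null set.

We let $H(V)$ be the space of all $f=(f_j)\in\bigoplus_jH^1(S_j)$ such that the traces of $f_j$ and $f_l$ agree at $\Ha^{n-1}$-almost every regular point of $S_j\cap S_l$. We put $Q_V:=\sum_jm_jQ_{S_j}$, and we let $N(V)$ be the largest dimension of a subspace of $H(V)$ on which $Q_V\le0$.

Given a disk $P=\overline B\cap\{h=0\}$ and a free boundary minimal hypersurface $S\ne P$, the \emph{flux measure} of $S$ through $P$ is
\[
\nu_S:=|\nabla^Sh|\,\Ha^{n-1}\llcorner(S\cap P\cap B).
\]

\begin{lemma}\label{flux}
We have
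\begin{equation}\label{flux identity}
Q_S(|h|,f)=-2\int f\,d\nu_S\qquad\text{for all } f\in H^1(S).
\end{equation}
The measure $\nu_S$ is non-zero, annihilates linear functions, and satisfies $\nu_S(B_r(z))\le Cr^{n-1}$. It defines a bounded functional on $H^1(P)$.
\end{lemma}

\begin{proof}
Let $\chi_\varepsilon(t)=\max(-1,\min(1,t/\varepsilon))$. For Lipschitz $f$ the equation $Q_S(h,\chi_\varepsilon(h)f)=0$ gives
\[
Q_S(|h|,f)=-\lim_{\varepsilon\downarrow0}\frac1\varepsilon\int_{S\cap\{|h|<\varepsilon\}}f|\nabla h|^2=-2\int f\,d\nu'
\]
for a Radon measure $\nu'$ on $S\cap P$. Inserting a cut-off function shows that $\nu'(B_r(z))\le Cr^{n-1}$. In particular $\nu'$ does not charge the points of $B$ where $S$ and $P$ are tangent.

Next take $f=(1-(1-|x|)/\delta)^+$. Since $\nabla h\cdot\nabla|x|=h+O(1-|x|)$ near $\partial S$, we have $Q_S(|h|,f)\to0$ as $\delta\downarrow 0$. Thus $\nu'(\partial B)=0$, and the coarea formula yields $\nu'=\nu_S$.

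Inserting $|f|$ gives $\int|f|\,d\nu_S\le C\|f\|_{H^1(S)}$, so \eqref{flux identity} extends to $H^1(S)$. The choice $f=1$ shows that $\nu_S\ne0$, and linear $f$ give $\int f\,d\nu_S=0$. Finally, by \cite{MZ} the growth bound implies $\int|g|\,d\nu_S\le C\|g\|_{W^{1,1}(P)}$.
\end{proof}

\section{The monotonicity formula}\label{monotonicity}
By \eqref{flux identity}, the function $|h|/2$ is a non-negative solution on $S$ of $\Delta w=\nu_S$ with the Robin boundary condition. The next theorem shows that the same problem has a non-negative solution on the disk. We write $\xi(y):=y/|y|^2$ and
\[
E(x,p):=\frac{|(x-p)^\perp|^2}{|x-p|^{n+2}},
\]
where $\perp$ denotes the component normal to $T_xS$.

\begin{theorem}[monotonicity identity]\label{identity}
Let $P$ be a disk and $S\ne P$ a free boundary minimal hypersurface. There is $w_S\in H^1(P)$ such that
\begin{equation}\label{w equation}
Q_P(w_S,g)=-\int g\,d\nu_S\qquad\text{for all }g\in H^1(P),
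\end{equation}
and such that for almost every $y\in P$
\begin{equation}\label{w formula}
w_S(y)=\frac n{2\omega}\int_S|h|\left(E(\cdot,y)+|y|^{2-n}E(\cdot,\xi(y))+n\int_0^1|sy|^{2-n}E(\cdot,\xi(sy))\,\frac{ds}{s^2}\right).
\end{equation}
\end{theorem}

We first describe the Green's function behind this formula. Let $\Phi$ be the radial fundamental solution in dimension $n$, normalized by $\Phi'(r)=-r^{1-n}/\omega$ and $\Phi(1)=0$. For $x\in\overline B$ and $y\in B$ set
\begin{gather*}
D:=(1-2x\cdot y+|x|^2|y|^2)^{1/2},\qquad R(x,y):=\Phi(D)-\frac{x\cdot y}\omega,\\
G(x,y):=\Phi(|x-y|)-\frac1\omega+R(x,y)+n\int_0^1R(x,sy)\,\frac{ds}{s^2}.
\end{gather*}
The function $R$ is smooth, and it is $O(|y|^2)$ as $y\to0$ together with its $x$-derivatives. So the integral is smooth in $x$. We claim that
\begin{equation}\label{robin}
x\cdot\nabla_xG-G=-\frac n\omega\,x\cdot y\qquad\text{for }|x|=1.
\end{equation}
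To see this, put $t=x\cdot y/\omega$. On $\partial B$ we have $|x-y|=D$ and
\[
x\cdot\nabla_x\big(\Phi(|x-y|)+\Phi(D)\big)=D\Phi'(D)=-(n-2)(R+t)-\frac1\omega .
\]
Hence the operator $x\cdot\nabla_x-1$ sends the sum of the first three terms of $G$ to $-nR-nt$. Since $x\cdot\nabla_xR(x,sy)=s\,\partial_sR(x,sy)$, it sends the last term to $n\int_0^1\partial_s(R(x,sy)/s)\,ds=nR$. This proves \eqref{robin}.

\begin{proof}[Proof of Theorem \ref{identity}]
Fix $y\in P\cap B$ with $y\ne0$, and denote the right hand side of \eqref{w formula} by $W(y)$. As $S$ is minimal,
\[
\Delta_S\Phi(|x-p|)=-\frac n\omega E(x,p)\qquad\text{for }x\ne p.
\]
Since $D=|y||x-\xi(y)|$, it follows that $2W(y)=-\int_{S\setminus\{y\}}|h|\,\Delta_SG(\cdot,y)$.

For small $\varepsilon>0$, define $G_\varepsilon$ by replacing $\Phi(|x-y|)$ in $B_\varepsilon(y)$ with $\Phi(\varepsilon)+(\varepsilon^2-|x-y|^2)/(2\omega\varepsilon^n)$. Then $G_\varepsilon$ is of class $C^{1,1}$. By \eqref{flux identity}, \eqref{robin} and an integration by parts,
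\[
-2\int G_\varepsilon\,d\nu_S=-\int_S|h|\,\Delta_SG_\varepsilon-\frac n\omega\int_{\partial S}|h|\,x\cdot y .
\]
Because $h(y)=0$, we have $|h|\le\varepsilon$ in $B_\varepsilon(y)$. This ball therefore contributes $O(\varepsilon)$ to the first integral on the right. Letting $\varepsilon\downarrow0$ we obtain
\begin{equation}\label{on S}
-\int G(x,y)\,d\nu_S(x)=W(y)-\frac n{2\omega}\int_{\partial S}|h|\,x\cdot y .
\end{equation}

The kernel of $Q_P$ consists of the linear functions, which $\nu_S$ annihilates. By the Fredholm alternative, \eqref{w equation} has a solution $w_S$. After adding a linear function we may assume that
\[
\int_{\partial P}w_S\,x\cdot y=\frac12\int_{\partial S}|h|\,x\cdot y\qquad\text{for all }y\in P.
\]
Given $\varphi\in C_c^\infty(P\cap B)$, the function $g=\int_PG(\cdot,y)\varphi(y)\,dy$ is smooth on $P$ and satisfies $-\Delta_Pg=\varphi$. Using \eqref{w equation} and \eqref{robin} we find
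\[
-\int g\,d\nu_S=\int_P\varphi(y)\left(w_S(y)-\frac n\omega\int_{\partial P}w_S\,x\cdot y\right)dy .
\]
Comparison with \eqref{on S} shows that $w_S=W$ almost everywhere.
\end{proof}

In the next two theorems $V=\sum_jm_jS_j$ is a configuration in which $S_1$ is not a disk, $P$ is a disk different from all the $S_j$, and $\nu:=\sum_jm_j\nu_{S_j}$.

\begin{theorem}[Poincar\'e inequality]\label{poincare}
If $g\in H^1(P)$ and $\int g\,d\nu=0$, then
\[
\int_{\partial P}g^2\le\int_P|\nabla g|^2,
\]
with equality if and only if $g$ is linear. If $g$ vanishes $\nu$-almost everywhere, then equality holds only for $g=0$.
\end{theorem}

\begin{proof}
Let $w=\sum_jm_jw_{S_j}$. Since $|x-y|\le2$, formula \eqref{w formula} gives
\[
w(y)\ge c(n)\int_{S_1}|h|\,|(x-y)^\perp|^2,\qquad c(n)>0 .
\]
The right hand side is continuous in $y$. Suppose that it vanishes at some $y\in P\cap B$. Then the field $y-x$ is tangent to $S_1$ everywhere, and it points inwards along $\partial S_1$. So the contractions with centre $y$ map $S_1$ into itself. This forces $y\in S_1$ and $S_1\subset y+T_yS_1$, which is excluded. Hence the trace of $w$ is positive $\nu$-almost everywhere, and
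\[
Q_P(w)=-\int w\,d\nu<0 .
\]
By \eqref{disk} we have $\int_{\partial P}w\neq0$, so there is $t\in\R$ with $\int_{\partial P}(g-tw)=0$. The hypothesis on $g$ says that $Q_P(w,g)=0$. Thus
\[
0\le Q_P(g-tw)=Q_P(g)+t^2Q_P(w).
\]
This proves $Q_P(g)\ge0$. In the case of equality $t=0$, and $g$ is linear by \eqref{disk}. If moreover $g=0$ $\nu$-almost everywhere, then the same conclusion applies to $|g|$, so $g=0$.
\end{proof}

\begin{theorem}[attaching a disk]\label{attach}
For every positive integer $m$ we have $N(V+mP)\le N(V)$.
\end{theorem}

\begin{proof}
Write $V'=V+mP$, and write elements of $H(V')$ as $f=(f_V,f_P)$. The function $|h|$ belongs to $H(V')$ and vanishes on $P$. By \eqref{flux identity} and the agreement of traces,
\[
Q_{V'}(|h|,f)=-2\int f_P\,d\nu,\qquad Q_{V'}(|h|)=0 .
\]
Let $U\subset H(V')$ be a finite-dimensional subspace on which $Q_{V'}\le0$, and set
\[
U_0:=\{f\in U:Q_{V'}(|h|,f)=0\},\qquad U_1:=U_0+\R|h| .
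\]
Then $Q_{V'}\le0$ on $U_1$, and $\dim U_1\ge\dim U$. The latter is clear if $|h|\notin U_0$. If $|h|\in U_0$, the Cauchy--Schwarz inequality for $-Q_{V'}$ on $U$ gives $U_0=U$.

Every $f\in U_1$ satisfies $\int f_P\,d\nu=0$. Theorem \ref{poincare} therefore yields
\[
Q_V(f_V)\le-mQ_P(f_P)\le0 .
\]
If $f_V=0$, then $f_P$ vanishes $\nu$-almost everywhere and $Q_P(f_P)=0$, so $f_P=0$. Hence $f\mapsto f_V$ is injective on $U_1$, and $\dim U\le N(V)$.
\end{proof}

\section{Crossing sheets}\label{crossing}
We now show that $H(V)$ is the right space for limits of functions on embedded hypersurfaces. The following lemma is the source of the information that embeddedness provides.

\begin{lemma}\label{reilly}
Let $M$ be a properly embedded minimal hypersurface of an open subset of $\R^{n+1}$. For every $g\in C_c^\infty(M)$,
\[
\int_M\int_M\frac{\Delta_Mg(x)\,g(y)}{|x-y|^{n-1}}\le0 .
\]
\end{lemma}

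\begin{proof}
Let $u$ be the Newtonian potential of $g\,\Ha^n\llcorner M$. It is continuous, harmonic off ${\rm spt}\,g$, and smooth up to $M$ from either side. Let $\gamma$ be a local unit normal and let $[\,\cdot\,]$ denote the jump across $M$ in the direction $\gamma$, so that $[u_\gamma]=-g$. By minimality $D^2u(\gamma,\gamma)=-\Delta_Mu$ on both sides. For tangent vectors $\tau$ we have $[D^2u(\gamma,\tau)]=-\partial_\tau g$. Therefore
\[
[D^2u(\gamma,Du)]=g\,\Delta_Mu-\nabla^M g\cdot\nabla^M u .
\]
Off ${\rm spt}\,g$ the field $D^2u\,Du$ has divergence $|D^2u|^2$, and it is $O(|x|^{-2n-1})$ at infinity. The divergence theorem gives
\[
0\le\int_{\R^{n+1}\setminus M}|D^2u|^2=-\int_M[D^2u(\gamma,Du)]=-2\int_Mu\,\Delta_Mg .\qedhere
\]
\end{proof}

\begin{lemma}\label{book}
Let $v_1,\dots,v_q\in\R^2$ be distinct unit vectors, and let $K_j=\R^{n-1}\times\R_+v_j$. Let $c_1,\dots,c_q\in\R$ satisfy $\sum c_j=0$ and $\sum c_jv_j=0$. Suppose that
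\begin{equation}\label{book inequality}
\sum_{j,l}c_jc_l\int_{K_j}\int_{K_l}\frac{\Delta_{K_j}\eta(x)\,\eta(y)}{|x-y|^{n-1}}\,dy\,dx\le0\qquad\text{for all }\eta\in C_c^\infty(\R^{n+1}).
\end{equation}
Then all $c_j$ vanish.
\end{lemma}

\begin{proof}
For $(z,p)\in\R^{n-1}\times\R^2$ take $\eta=\zeta(z/L)\psi(|p|)$. Here $0\ne\zeta\in C^\infty_c(\R^{n-1})$, and $\psi\in C_c^\infty([0,\infty))$ equals $1$ near $0$. For any $\zeta_1,\zeta_2\in C_c^\infty(\R^{n-1})$ we have, as $d/L\to0$,
\[
L^{1-n}\iint\frac{\zeta_1(z/L)\zeta_2(z'/L)}{(|z-z'|^2+d^2)^{(n-1)/2}}\,dz\,dz'=\Ha^{n-2}(\Sp^{n-2})\log\frac Ld\int\zeta_1\zeta_2+C(\zeta_1,\zeta_2)+o(1).
\]
We use this with $d=|sv_j-tv_l|$. The terms independent of $d$ cancel because $\sum c_j=0$, and the term containing $\Delta\zeta$ carries a factor $L^{-2}$. As $L\to\infty$, \eqref{book inequality} becomes
\[
J(\psi):=\sum_{j,l}c_jc_l\int_0^\infty\!\!\int_0^\infty\psi''(s)\psi(t)\log|sv_j-tv_l|\,ds\,dt\ge0 .
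\]
Let $\theta_{jl}\in[0,2\pi)$ be the angle from $v_j$ to $v_l$. We integrate by parts once in each variable; the case $\theta_{jl}=0$ follows by continuity in the angle. The result is
\[
J(\psi)=-\iint\psi'(s)\psi'(t)F(t/s)\,ds\,dt,\qquad F(\tau):=\sum_{j,l}c_jc_l\,{\rm Re}\big(e^{-i\theta_{jl}}\log(1-\tau e^{i\theta_{jl}})\big).
\]
The function $F$ is locally integrable, and $F(\tau)=O(\tau)$ as $\tau\to0$. As $\tau\to\infty$ the terms in $\log\tau$ cancel, since $\sum c_jc_l\cos\theta_{jl}=0$. Thus $F(\tau)=F_\infty+O(1/\tau)$, where
\[
F_\infty=-\sum_{j,l}c_jc_l(\pi-\theta_{jl})\sin\theta_{jl}.
\]
Fix a smooth, compactly supported probability density $\chi$ on $\R$, and choose $\psi$ so that $-\psi'(s)=(Ts)^{-1}\chi(T^{-1}\log s)$. The function $F(e^u)-F_\infty 1_{\{u>0\}}$ is integrable over $\R$, so $J(\psi)\to-F_\infty/2$ as $T\to\infty$. Hence $F_\infty\le0$.

We finish as in Hurwitz's proof of the isoperimetric inequality. On $[0,2\pi]$,
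\[
(\pi-\theta)\sin\theta=1+\frac12\cos\theta-2\sum_{m\ge2}\frac{\cos m\theta}{m^2-1}.
\]
Regard the $v_j$ as complex numbers and put $\hat c_m=\sum_jc_jv_j^m$. Then $\hat c_0=\hat c_1=0$ and $F_\infty=2\sum_{m\ge2}|\hat c_m|^2/(m^2-1)$. So every $\hat c_m$ vanishes, and hence so does every $c_j$.
\end{proof}

For the next statement, let $M_i$ be properly embedded minimal hypersurfaces of an open set $O\subset\R^{n+1}$, with weight measures $\mu_i$. Assume that they converge as varifolds to $\sum_jm_jS_j$, with weight measure $\mu$, where the smooth hypersurfaces $S_j$ meet pairwise transversally, and exactly along one $(n-1)$-dimensional submanifold $Z$. Locally $Z$ divides each $S_j$ into two \emph{pages}.

\begin{prop}\label{coupling}
Let $\varphi_i\in C^\infty(M_i)$ satisfy
\[
\sup_{M_i}|\varphi_i|+\int_{M_i}\big(|\nabla\varphi_i|^2+|\Delta\varphi_i|\big)\le C,
\]
and suppose that $\varphi_i\mu_i\to\varphi\mu$ weakly. Then $\varphi$ is of class $H^1$ on each page, locally up to $Z$. Its traces from all the pages agree $\Ha^{n-1}$-almost everywhere on $Z$.
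\end{prop}

\begin{proof}
The convergence $\varphi_i\mu_i\to\varphi\mu$ also holds on the Grassmann bundle. Indeed, any limit there is absolutely continuous with respect to the limit varifold, which is rectifiable. We may assume that $(|\nabla\varphi_i|^2+|\Delta\varphi_i|)\mu_i$ converges to a Radon measure $\lambda$. Stationarity of $M_i$ gives, for $X\in C_c^1(O,\R^{n+1})$ and $c\in\R$,
\begin{equation}\label{weak derivative}
\left|\int(\varphi-c)\,{\rm div}X\,d\mu\right|\le\|X\|_{L^2(\mu)}\,\lambda({\rm spt}X)^{1/2},
\end{equation}
where the divergence is tangential. This proves the first assertion.

At $\Ha^{n-1}$-almost every $z\in Z$ we have $\lambda(B_r(z))=O(r^{n-1})$, and on each page the mean of $|\varphi-a_j|$ over $B_r(z)$ tends to zero, where $a_j$ is the trace at $z$ from that page (see \cite{EG}). Fix such a point. Let $K_j$ be the tangent half-spaces of the pages, $v_j$ their directions, and $\vartheta_j$ their multiplicities. Choose $c$ so that the numbers $c_j:=\vartheta_j(a_j-c)$ have sum zero. Under dilation about $z$, the measure $(\varphi-c)\mu$ converges to $\sum c_j\Ha^n\llcorner K_j$, also on the Grassmann bundle.

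Insert $X((x-z)/r)$ into \eqref{weak derivative}. The right hand side is $O(r^{n-1/2})$. Dividing by $r^{n-1}$ and letting $r\downarrow0$, we obtain $\sum c_j\int_{K_j}{\rm div}X=0$ for all $X$. This means that $\sum c_jv_j=0$.

Next let $\eta\in C_c^\infty(\R^{n+1})$ and $\eta_r(x)=\eta((x-z)/r)$. We apply Lemma \ref{reilly} to $g_i=(\varphi_i-c)\eta_r$, for which
\[
\Delta g_i=(\varphi_i-c)\,{\rm tr}_{TM_i}D^2\eta_r+2\nabla\varphi_i\cdot\nabla\eta_r+\eta_r\Delta\varphi_i .
\]
The interior monotonicity formula gives $\mu_i(B_s(x))\le Cs^n$ near $z$. Consequently the potentials $\int g_i(y)|x-y|^{1-n}d\mu_i(y)$ are $O(r)$. As $i\to\infty$ they converge uniformly on ${\rm spt}\,\eta_r$ to the potential $u_r$ of $(\varphi-c)\eta_r\mu$. It follows that
\[
\int(\varphi-c)\,({\rm tr}_{T\mu}D^2\eta_r)\,u_r\,d\mu\le Cr\left(r^{n/2-1}\lambda({\rm spt}\,\eta_r)^{1/2}+\lambda({\rm spt}\,\eta_r)\right)=O(r^{n-1/2}).
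\]
We divide by $r^{n-1}$ and let $r\downarrow 0$. The rescaled potentials converge uniformly for the same reason as before, and we arrive at \eqref{book inequality}. By Lemma \ref{book}, $a_j=c$ for every $j$.
\end{proof}

Over a piece of higher multiplicity a function may take different values on different sheets. In the next proposition $f$ is the mean of these values and $g$ is their standard deviation.

\begin{prop}\label{limit}
Let free boundary minimal hypersurfaces $M_i$ converge as varifolds in $\R^{n+1}$ to a configuration $V=\sum_jm_jS_j$. Let $f_i\in C^\infty(M_i)$ be harmonic, with $\int_{M_i}|\nabla f_i|^2+\int_{\partial M_i}f_i^2\le C$. Then there are $f,g\in H(V)$ such that, along a subsequence, $f_i\mu_i\to f\mu$ and
\begin{align}
\lim\int_{\partial M_i}f_i^2&=\sum_jm_j\int_{\partial S_j}(f^2+g^2),\label{norm}\\
\liminf Q_{M_i}(f_i)&\ge Q_V(f)+Q_V(g).\label{lsc}
\end{align}
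Moreover, $g=0$ on every $S_j$ with $m_j=1$.
\end{prop}

\begin{proof}
By \eqref{first variation},
\begin{equation}\label{boundary norm}
\int_{\partial M_i}f_i^2=\int_{M_i}\big(nf_i^2+2f_i\,x\cdot\nabla f_i\big).
\end{equation}
So $f_i$ is bounded in $L^2(\mu_i)$. The Michael--Simon inequality \cite{MS}, in the form $\|\varphi\|_{L^{n/(n-1)}}\le C(\int_{M_i}|\nabla\varphi|+\int_{\partial M_i}|\varphi|)$ with $\varphi=f_i^2$, bounds $f_i$ in $L^{2n/(n-1)}(\mu_i)$. Hence $f_i$, $f_i^2$, $\nabla f_i$ and $f_i\nabla f_i$ are bounded in $L^p(\mu_i)$ for some $p>1$. Along a subsequence their products with $\mu_i$ converge on the Grassmann bundle to
\[
f\mu,\qquad b\mu,\qquad\alpha\mu,\qquad\beta\mu,
\]
respectively. The fields $\alpha\in L^2(\mu)$ and $\beta\in L^1(\mu)$ are tangential. By stationarity of $M_i$, we have $\nabla f=\alpha$ and $\nabla b=2\beta$ on $(S_j\cap B)\setminus Z$. We may also assume that $|\nabla f_i|^2\mu_i$ converges, and we denote by $\rho$ the density with respect to $\mu$ of the absolutely continuous part of its limit.

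Since $\Delta f_i^2=2|\nabla f_i|^2$, the mean value inequality bounds $f_i$ uniformly on compact subsets of $B$. Thus Proposition \ref{coupling} applies to $f_i$ and to $f_i^2$ near every regular point of $Z$. Closed $\Ha^{n-1}$-null sets are removable for Sobolev functions. We conclude that $f\in H(V)$, that $b\in W^{1,1}(S_j)$, and that the traces of $b$ agree along $Z$.

For constant vectors $p,q$ the measures $|\nabla f_i+p+f_iq|^2\mu_i$ are non-negative. So at $\mu$-almost every point
\[
\rho+|p|^2+b|q|^2+2\alpha\cdot p+2\beta\cdot q+2f\,p\cdot q\ge0\qquad\text{for all }p,q .
\]
With $p=-\alpha-fq$ and $v:=b-f^2$ this reads $\rho-|\alpha|^2+2(\beta-f\alpha)\cdot q+v|q|^2\ge0$. Therefore $v\ge0$, $\rho\ge|\nabla f|^2$, and
\[
|\nabla v|^2\le4v\,(\rho-|\nabla f|^2).
\]
Approximating by $\sqrt{v+\varepsilon}$, we see that $g:=\sqrt v$ lies in $H^1(S_j)$ and that $|\nabla f|^2+|\nabla g|^2\le\rho$. Traces are approximate limits, so those of $g$ agree along $Z$, and $g\in H(V)$.

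Passing to the limit in \eqref{boundary norm} and applying \eqref{first variation} on each $S_j$ gives \eqref{norm}. Together with the bound by $\rho$, this gives \eqref{lsc}. Finally, if $m_j=1$, Allard's theorem \cite{All} shows that $M_i$ converges smoothly with one sheet near each point of $(S_j\cap B)\setminus Z$. There the bounded harmonic functions $f_i$ converge locally uniformly, so $b=f^2$.
\end{proof}

\section{Applications}\label{applications}
Theorem \ref{main} is the case $r=1$ of the following statement, which says that the flat part of a limit may be discarded.

\begin{theorem}\label{general}
Let $\Sigma_1,\dots,\Sigma_r$, $r\ge1$, be distinct non-flat free boundary minimal hypersurfaces, and put $V_0=\Sigma_1+\dots+\Sigma_r$. Suppose that free boundary minimal hypersurfaces $M_i$ converge as varifolds to $V=V_0+m_1P_1+\dots+m_kP_k$, where the $P_j$ are distinct disks. Then $N(M_i)\le N(V_0)$ for all large $i$.
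\end{theorem}

\begin{proof}
Suppose that $N(M_i)\ge d$ along a subsequence. Choose Steklov eigenfunctions $f_i^1,\dots,f_i^d$ with eigenvalues at most $1$ that are orthonormal in $L^2(\partial M_i)$. By Proposition \ref{limit} we may assume that $f_i^l\mu_i\to f^l\mu$ with $f^l\in H(V)$.

Fix a unit vector $t\in\R^d$ and apply Proposition \ref{limit} to $\sum_lt_lf_i^l$. With $f=\sum_lt_lf^l$ we obtain $g\in H(V)$, vanishing on $V_0$, such that
\[
Q_V(f)+\sum_jm_jQ_{P_j}(g)\le0 .
\]
By \eqref{norm}, the functions $f$ and $g$ are not both zero.

Since $g\in H(V)$ and $g=0$ on $\Sigma_1$, the restriction of $g$ to $P_j$ vanishes almost everywhere for the flux measure of $\Sigma_1$ through $P_j$. Theorem \ref{poincare}, applied to the configuration $\Sigma_1$, shows that $Q_{P_j}(g)\ge0$, with equality only if $g=0$ on $P_j$. It follows that $Q_V(f)\le0$. It also follows that $f\ne0$, because $f=0$ would imply $g=0$.

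Thus $f^1,\dots,f^d$ span a $d$-dimensional space on which $Q_V\le0$. Applying Theorem \ref{attach} $k$ times, we get $d\le N(V)\le N(V_0)$.
\end{proof}

For the critical catenoid $K$, separation of variables gives $N(K)=4$ (see \cite{FS}). We therefore have the following.

\begin{cor}
Let $V$ be the sum of $K$ and finitely many equatorial disks, in any position and with any multiplicities. Every embedded free boundary minimal surface that is sufficiently close to $V$ as a varifold has $\sigma_1=1$, and its first eigenspace consists of the linear functions.
\end{cor}

\begin{rmk}
The curved piece is essential in Theorems \ref{poincare} and \ref{attach}. On the union of the disks $\{x_1=0\}$ and $\{x_2=0\}$, the non-linear function $|x_1|-|x_2|$ lies in the kernel of $Q_V$. Hence $N(V)\ge n+3$ for this configuration, whereas a single disk has $N=n+1$.
\end{rmk}

\section{Minimal hypersurfaces of the sphere}\label{closed}
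In this section hypersurfaces are closed, connected, embedded and minimal in $\Sp^{n+1}$, $n\ge2$. We put
\[
Q_S(f):=\int_S\big(|\nabla f|^2-nf^2\big),
\]
and $N(S)$ now denotes the number of Laplace eigenvalues in $[0,n]$. If $S$ is not totally geodesic, then $N(S)=n+2$ means that $\lambda_1(S)=n$ and that all first eigenfunctions are linear.

\begin{theorem}\label{sphere}
Suppose that $\Sigma$ is not totally geodesic and that $M_i$ converges as varifolds to $\Sigma+m_1P_1+\dots+m_kP_k$, where the $P_j$ are great $n$-spheres. Then $N(M_i)\le N(\Sigma)$ for all large $i$. In particular, if $N(\Sigma)=n+2$, then Yau's conjecture holds for $M_i$ for all large $i$.
\end{theorem}

\begin{proof}
Configurations, the spaces $H(V)$ and the flux measures are defined as before. Lemma \ref{flux} holds with the same proof, without boundary terms. The implication \eqref{disk} holds with the hypothesis $\int_Pg=0$. Two steps require a new argument.

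The first is the monotonicity identity. Let $c=(n+1)/\Ha^n(\Sp^n)$. The distribution $-\delta_y+c\,x\cdot y$ on $\Sp^n$ annihilates linear functions. So there is $G\in C^\infty([-1,1))$ with
\[
(\Delta_{\Sp^n}+n)G(x\cdot y)=-\delta_y+c\,x\cdot y .
\]
For $t<1$ this means $(1-t^2)G''-ntG'+nG=ct$. Differentiating gives $(1-t^2)G'''-(n+2)tG''=c$, whence
\[
G''(t)=c\,(1-t^2)^{-\frac{n+2}2}\int_{-1}^t(1-s^2)^{\frac n2}\,ds>0\qquad(-1<t<1).
\]
On a minimal hypersurface $S$ the function $t=x\cdot y$ satisfies $\Delta t=-nt$ and $|\nabla t|^2=1-t^2-|y^\perp|^2$, where $y^\perp$ is the component of $y$ normal to $S$ in $\Sp^{n+1}$. Hence
\[
(\Delta_S+n)G(t)=ct-G''(t)|y^\perp|^2\qquad\text{for }x\ne y.
\]
Let $P=\Sp^{n+1}\cap\{h=0\}$ be different from $S$, and let $y\in P$. Continue $G$ affinely for $t>1-\varepsilon^2$ and insert the result into \eqref{flux identity}. On the cap $\{t>1-\varepsilon^2\}$ we have $|h|=O(\varepsilon)$, and $\Delta_S+n$ applied to the continued function is $O(\varepsilon^{-n})$. So the cap contributes $O(\varepsilon)$, and in the limit
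\[
-\int G(x\cdot y)\,d\nu_S(x)+\frac c2\int_S|h|\,x\cdot y=\frac12\int_S|h|\,G''(x\cdot y)\,|y^\perp|^2=:w_S(y).
\]
Since $\nu_S$ annihilates linear functions, the left hand side solves $(\Delta_P+n)w_S=\nu_S$ in the sense of distributions. As $\nu_S\in H^{-1}(P)$, we have $w_S\in H^1(P)$, and \eqref{w equation} holds.

The right hand side is at least a positive multiple of $\int_S|h||y^\perp|^2$. If this integral vanishes, then $S$ is invariant under the conformal dilations fixing $\pm y$. In that case $S$ contains $y$ and coincides with its tangent great sphere there. The proofs of Theorems \ref{poincare} and \ref{attach} now apply.

The second step is Proposition \ref{limit}. Let $f_i$ be a fixed linear combination of $d$ normalized eigenfunctions of $M_i$ with eigenvalues at most $n$. Each eigenfunction extends to a harmonic function on the minimal cone over $M_i$ that is homogeneous of a degree in $[0,1]$. The mean value inequality therefore bounds $f_i$ and $\Delta f_i$ uniformly. Away from the origin the cones are embedded minimal hypersurfaces of $\R^{n+2}$, and they converge to the cone over the limit configuration. We apply Proposition \ref{coupling}, in dimension $n+1$, to the $0$-homogeneous extensions of $f_i$ and $f_i^2$. It shows that the traces of their limits agree along $Z$. The remainder of the proof of Proposition \ref{limit} then yields $f,g\in H(V)$ such that $g=0$ on $\Sigma$, \eqref{lsc} holds, and
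\[
\int_{M_i}f_i^2\to\int(f^2+g^2)\,d\mu .
\]
With this in place of \eqref{norm}, the proof of Theorem \ref{general} gives the result.
\end{proof}

\begin{rmk}
The minimal Clifford hypersurfaces $\Sp^p(\sqrt{p/n})\times\Sp^{n-p}(\sqrt{(n-p)/n})$ have $N=n+2$. Thus Yau's conjecture holds for every embedded minimal hypersurface that is sufficiently close to the union of one of them with finitely many great spheres.
\end{rmk}

\end{document}
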